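\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The KPZ fixed point solves Burgers' equation]{Beyond the one-half power law:\\ the KPZ fixed point solves the inviscid Burgers equation}
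\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The KPZ fixed point $h$ is the scaling limit of polymer weight profiles in Brownian last passage percolation. It obeys a one-half power law: an increment over a short distance $\e$ has mean square close to $2\e$. We show that the first correction to this law is the velocity of growth. For every initial condition of at most linear growth, and with $\nabla_\e$ the difference quotient on scale $\e$, almost surely $(\nabla_\e h)^2-2/\e$ converges to $4\partial_t h$ as a space-time distribution. Hence the slope of the KPZ fixed point is a random weak solution of Burgers' equation with no viscosity and no forcing. We bound the error by $\e^{1/4-o(1)}$, prove a chain rule with a third-order correction, and compute the second-order term in the short-distance covariance of the Airy$_1$ and Airy$_2$ processes.
\end{abstract}

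\maketitle
\tableofcontents

\section{Introduction}

A growing interface in the Kardar--Parisi--Zhang (KPZ) universality class fluctuates at time $n$ by $n^{1/3}$ and is correlated over distances $n^{2/3}$. Below that distance, its height varies as the square root of the horizontal displacement. The common scaling limit of such interfaces is the KPZ fixed point, a Markov process $(h_t)_{t\ge0}$ of random functions on $\R$. Matetski, Quastel and Remenik \cite{MQR} constructed it by computing its transition probabilities. It also has a variational description \cite{NQR} in terms of the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}.

Neither description is a differential equation, although there is an obvious candidate. In the KPZ equation
\[
\partial_th=\tfrac14(\partial_xh)^2+\text{viscosity}+\text{white noise},
\]
zooming out by a spatial factor $\lambda$ with the KPZ exponents preserves the nonlinear term. It multiplies the viscosity by $\lambda^{-1/2}$ and the noise by $\lambda^{-1/4}$. The formal limit, which is discussed in \cite{CQR,MQR}, is
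\begin{equation}\label{e.formal}
\partial_th=\tfrac14(\partial_xh)^2-\infty .
\end{equation}
The fixed point cannot be the viscosity solution of this Hamilton--Jacobi equation, since it is random even when $h_0\equiv0$. Nor is the right-hand side defined, since the one-half power law makes $\partial_xh$ as rough as white noise.

That power law has been studied closely. Hammond \cite{Ham} proved a modulus of continuity for weight profiles in Brownian last passage percolation (LPP), uniformly in the scaling parameter and in general initial data. The narrow wedge limit is locally absolutely continuous with respect to Brownian motion \cite{CH}, with bounded density \cite{D2}. For general data, absolute continuity is due to Sarkar and Vir\'ag \cite{SV}; quantitative and mutual versions are due to Tassopoulos and Sarkar \cite{TS1,TS2}. These results concern the resemblance of a profile to Brownian motion. Here we measure its departure from Brownian behaviour, and find that this departure is what drives the growth. Our two main conclusions are these.

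\begin{itemize}
\item Theorem~\ref{t.main} states that the KPZ fixed point satisfies \eqref{e.formal} almost surely, once the slope is replaced by a difference quotient on scale $\e$, the infinite constant by $(2\e)^{-1}$, and $\e$ is sent to zero. No noise term remains.
\item Theorem~\ref{t.chain} gives the evolution of $\beta(h)$ for any smooth function $\beta$. It has an It\^o-type correction of third order.
\end{itemize}

We know of no earlier pathwise differential equation for the KPZ fixed point. Quastel and Remenik \cite{QR} found differential equations, of Kadomtsev--Petviashvili type, for its \emph{distribution functions}, and we will use the kernel identities that underlie their work. The closest pathwise results concern the KPZ equation. The energy solutions of Gon\c{c}alves and Jara \cite{GJ}, shown to be unique in \cite{GP}, define the nonlinearity by mollifying and then averaging over space and time, as we do. Their estimates rest on the symmetric part of the generator, which comes from the viscosity and the noise, and so is absent at the fixed point. The lack of a noise term in Theorem~\ref{t.main} is consistent with the theorem of Himwich and Parekh \cite{HP} that the directed landscape is a black noise.

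\subsection{Brownian LPP and its scaling limit}

Let $B_k$, $k\in\mathbb Z$, be independent two-sided standard Brownian motions. For $x\le y$ and integers $i\le j$, set
\[
\mathsf M(x,i;y,j)=\max_{x=z_i\le\dots\le z_{j+1}=y}\ \sum_{k=i}^j\big(B_k(z_{k+1})-B_k(z_k)\big).
\]
A maximizing list is called a geodesic. Give the point $z$ on line $k$ the scaled position $(z-k)/(2n^{2/3})$ and the scaled time $k/n$, and define
\[
\cL_n(x,s;y,t)=n^{-1/3}\Big(\mathsf M\big(ns+2n^{2/3}x,\lfloor ns\rfloor;nt+2n^{2/3}y,\lfloor nt\rfloor\big)-2n(t-s)-2n^{2/3}(y-x)\Big).
\]
This is $2^{1/2}$ times the polymer weight of \cite{Ham}. By \cite[Theorem 1.5]{DOV}, $\cL_n$ converges in law, uniformly on compact subsets of $\{s<t\}$, to the \emph{directed landscape} $\cL$.

\begin{definition}
For $A\ge1$, let $\cI_A$ be the set of upper semicontinuous $f:\R\to[-\infty,\infty)$ such that $f(x)\le A(1+|x|)$ for all $x$, and $\max_{|x|\le A}f(x)\ge-A$. The \emph{KPZ fixed point} started from $f\in\cI_A$ is
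\[
h_t(y)=\sup_{x\in\R}\big(f(x)+\cL(x,0;y,t)\big),\qquad t>0 .
\]
\end{definition}

This is the class of initial data treated in \cite{Ham}. Semicontinuity is no restriction, because $h$ is unchanged when $f$ is replaced by its upper semicontinuous envelope.

\subsection{Main results}

For a function $g$ on $\R$, write
\[
\nabla_\e g(z)=\e^{-1}\big(g(z+\e/2)-g(z-\e/2)\big).
\]
An \emph{$M$-rectangle} is a set $[x,y]\times[s,t]\subseteq[-M,M]\times[M^{-1},M]$.

\subsubsection{The evolution equation}

\begin{theorem}\label{t.main}
Let $f\in\cI_A$ and $M\ge2$. Almost surely,
\begin{equation}\label{e.main}
\int_x^y\big(h_t(z)-h_s(z)\big)\,dz=\lim_{\e\searrow0}\ \frac14\int_s^t\!\!\int_x^y\Big(\big(\nabla_\e h_r(z)\big)^2-\frac2\e\Big)\,dz\,dr ,
\end{equation}
uniformly over $M$-rectangles. For $p\ge1$, $\eta>0$ and $\e\in(0,1]$, the supremum over $M$-rectangles of the error at scale $\e$ has $L^p$ norm at most $C\e^{1/4-\eta}$, where $C=C(A,M,p,\eta)$.
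\end{theorem}

At a fixed time, the inner integral on the right fluctuates on the scale $\e^{-1/2}$. The convergence is therefore a result of cancellation in time as well as in space.

The theorem passes back to Brownian LPP. If $f=-\infty$ outside a compact set, the profiles built from $\cL_n$ converge in law to $h$ locally uniformly. For these profiles, the error in \eqref{e.main} thus vanishes in probability as $n\to\infty$ and then $\e\searrow0$.

\subsubsection{Random solutions of Burgers' equation}
The limit does not depend on how the slope is smoothed, and the divergent constant disappears upon differentiation in space.

\begin{corollary}\label{c.burgers}
Let $f\in\cI_A$ and $\fu=\partial_xh$. Almost surely, the following holds for every $\rho\in C_c^\infty(\R)$ with integral one. Put $\rho_\e=\e^{-1}\rho(\cdot/\e)$, and let $*$ denote convolution in space. Then, as distributions on $\R\times(0,\infty)$,
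\[
\partial_th=\frac14\lim_{\e\searrow0}\Big((\fu*\rho_\e)^2-\frac{2\|\rho\|_2^2}{\e}\Big)
\qquad\text{and}\qquad
\partial_t\fu=\frac14\lim_{\e\searrow0}\partial_x(\fu*\rho_\e)^2 .
\]
If $f$ is finite and continuous, then $h_t\to f$ locally uniformly as $t\searrow0$.
\end{corollary}

The second equation is the inviscid Burgers equation, with no forcing and no counterterm. From zero initial data it has the solution $\fu\equiv0$. It also has a random solution, whose profile at each positive time is the derivative of a rescaled Airy$_1$ process.

By conditioning, the corollary applies when $f$ is a Brownian motion of rate two, independent of $\cL$. The law of $\fu$ is then constant in time \cite{MQR}. So the inviscid Burgers equation has a stationary Markov solution whose marginals are white noise.

\subsubsection{A chain rule}
Let $\cB$ be the set of $\beta\in C^4(\R)$ whose first four derivatives are at most one in absolute value.

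\begin{theorem}\label{t.chain}
Let $f\in\cI_A$, $M\ge2$ and $\beta\in C^4(\R)$. Almost surely, uniformly over $M$-rectangles,
\[
\int_x^y\big(\beta(h_t)-\beta(h_s)\big)\,dz=\lim_{\e\searrow0}\frac14\int_s^t\!\!\int_x^y\Big(\nabla_\e\beta(h_r)\,\nabla_\e h_r-\frac2\e\beta'(h_r)\Big)dz\,dr+\frac1{12}\int_s^t\!\!\int_x^y\beta'''(h_r)\,dz\,dr .
\]
If $\beta\in\cB$, the error bound of Theorem~\ref{t.main} holds, with a constant independent of $\beta$.
\end{theorem}

As in It\^o calculus, the coefficient of the correction goes with the chosen discretization of the product. For $\beta(a)=e^{\lambda a}$, the correction is a growth rate of $\lambda^3/12$. This equals $\sup_{a>0}(\lambda a-\frac43a^{3/2})$, the rate dictated by the Tracy--Widom upper tail.

\subsubsection{The second-order term in the one-half power law}
The preceding results rest on a two-point estimate that is uniform in the initial data.

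\begin{theorem}\label{t.twopoint}
There is an absolute constant $C$ with the following property. Let $f\in\cI_A$, $\beta\in\cB$, $t\in[1,2]$ and $\e\in(0,1]$. Then $\E\beta(h_t(0))$ is continuously differentiable in $t$, and
\[
\Big|\,\E\big[\nabla_\e\beta(h_t)(0)\,\nabla_\e h_t(0)\big]-\frac2\e\,\E\beta'(h_t(0))-4\,\partial_t\E\beta(h_t(0))+\frac13\,\E\beta'''(h_t(0))\Big|\le CA^C\e^{1/2}.
\]
\end{theorem}

Taking $\beta(a)=a$, and using translation and scaling, we obtain for every $t>0$ and $x\in\R$ that
\begin{equation}\label{e.second}
\E\big(h_t(x+\e/2)-h_t(x-\e/2)\big)^2=2\e+4\e^2\,\partial_t\E h_t(x)+O(\e^{5/2}).
\end{equation}

\begin{corollary}\label{c.airy}
Let $m_1\approx-1.2065$ and $m_2\approx-1.7711$ be the means of the GOE and GUE Tracy--Widom laws. For $i\in\{1,2\}$, the Airy$_i$ process satisfies
\[
\E\big(\mathcal A_i(\e)-\mathcal A_i(0)\big)^2=2\e+\tfrac43m_i\,\e^2+O(\e^{5/2}).
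\]
\end{corollary}

The leading term for $\mathcal A_2$ is due to Pr\"ahofer and Spohn \cite{PS}. Gu, Quastel and Xian \cite{GQX} have recently related the covariance in the flat case to the coalescence of geodesics.

We do not prove a uniqueness theorem for \eqref{e.formal}, nor that the exponent $1/4$ is optimal. The null sets in our theorems may depend on $f$.

\subsection{The road map}

Section~\ref{s.basics} collects what we need about the directed landscape.

Section~\ref{s.twopoint} proves Theorem~\ref{t.twopoint}. We show that the Fredholm determinant for the two-point law is holomorphic in $\e^{1/2}$, and compute its first Taylor coefficients. Direct bounds on the determinant are far too large to control the remainder. However, the determinant is a probability when $\e$ is real, and the maximum principle turns this fact into a bound that is polynomial in $A$.

Section~\ref{s.collective} passes from expectations to sample paths. Call the difference of the two sides of the equation the \emph{defect}. Theorem~\ref{t.twopoint} implies that the defect accumulated over a duration $\tau$, when predicted from a time $\tau$ earlier, has size about $\e^{1/2}$ for every $\tau\ge\e^{3/2}$. We split the defect into martingale differences on dyadic time scales. On scale $\tau$, these cancel between boxes of duration $\tau$ and width $\tau^{2/3}$, which leaves a total of $\e^{1/2}\tau^{-1/6}\le\e^{1/4}$. This argument takes the place of the second-order Boltzmann--Gibbs principle of \cite{GJ}, which is also proved scale by scale.

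Section~\ref{s.proofs} derives the remaining results.

\section{The basics: notation, scaling, regularity and decoupling}\label{s.basics}

\subsection{Notation and inputs}
We write $\|\cdot\|_p$ for the $L^p(\PP)$ norm. The $\sigma$-field generated by $\cL$ up to time $r$ is $\cF_r$, and $\E_r=\E[\,\cdot\mid\cF_r]$. A quantity is $O(\e^\infty)$ if it is $O(\e^k)$ for every $k$. Constants may change from line to line.

We use the following facts from \cite{DOV}.

\begin{enumerate}
\item[(L1)] (Definition 10.1 and Lemma 10.2.) The landscape is continuous, and its restrictions to disjoint time intervals are independent. For $r<s<t$,
\[
\cL(x,r;y,t)=\max_z\big(\cL(x,r;z,s)+\cL(z,s;y,t)\big).
\]
Its law is invariant under translations, under spatial reflection, and under replacement by $\ell^{-1/2}\cL(\ell x,\ell^{3/2}s;\ell y,\ell^{3/2}t)$.

\item[(L2)] (Corollary 10.7.) There is a random variable $\fc\ge1$, with all moments finite, such that for all $x,y$ and $s<t$,
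\[
\Big|\cL(x,s;y,t)+\frac{(y-x)^2}{t-s}\Big|\le\fc\,(t-s)^{1/3}\log^2\Big(2+|x|+|y|+|s|+|t|+\frac1{t-s}\Big).
\]

\item[(L3)] (Proposition 10.5.) Let $M\ge2$, $\eta\in(0,1/4)$ and $k\ge1$. Let $H_k$ be the least constant such that
\[
|\cL(x,0;y,t)-\cL(x,0;y',t')|\le H_k\big(|y-y'|^{1/2-\eta}+|t-t'|^{1/3-\eta}\big)
\]
whenever $|x|\le k$, $|y|,|y'|\le M$ and $t,t'\in[M^{-1},M]$. Then $\|H_k\|_p\le Ck^C$, with $C=C(M,\eta,p)$.

\item[(L4)] (Theorem 1.1 and Proposition 12.3.) In scaled coordinates, the geodesic for $\cL_n(x,s;x,t)$ converges in law, uniformly, to a random function $\Pi$. It satisfies $\PP(\sup|\Pi-x|\ge m(t-s)^{2/3})\le Ce^{-cm^3}$.
\end{enumerate}

\subsection{The scaling principle}
Let $r,\ell>0$ and $z\in\R$. By (L1), conditionally on $\cF_r$, the process
\begin{equation}\label{e.scaling}
\hat h_t(y)=\ell^{-1/2}\big(h_{r+\ell^{3/2}t}(z+\ell y)-h_r(z)\big)
\end{equation}
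is the KPZ fixed point started from $\hat h_0$.

\subsection{Two simple lemmas}

\begin{lemma}\label{l.reg}
Let $f\in\cI_A$.
\begin{enumerate}
\item For $t\in[1,2]$ and $|y|\le1$, we have $\|h_t(y)\|_p\le C_pA^2$.
\item Let $M\ge2$ and $\eta\in(0,1/4)$. There is a random variable $H\ge1$, each of whose moments is bounded in terms of $(A,M,\eta)$, such that the following holds. For $r,r'\in[M^{-1},M]$, $|y|,|y'|\le M$ and $z\in\R$, we have $|h_r(y)|\le H$ and
\begin{align}
|h_r(y)-h_{r'}(y')|&\le H\big(|y-y'|^{1/2-\eta}+|r-r'|^{1/3-\eta}\big),\label{e.holder}\\
h_r(z)-h_r(y)&\le H\big(|z-y|^{1/2-\eta}+|z-y|\big).\label{e.growth}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ depend on $M$. For $r\in[M^{-1},M]$, (L2) gives
\[
|\cL(x,0;z,r)+(z-x)^2/r|\le C\fc(1+|x|+|z|).
\]
The upper bound on $f$ then yields $h_r(z)\le C(A+\fc)^2(1+|z|)$ for all $z$. The lower bound on $f$ yields $h_r(y)\ge-C(A+\fc)^2$ for $|y|\le M+1$. This proves (1).

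The same bounds confine the supremum defining $h_r(y)$, for $|y|\le M+1$, to $|x|\le k:=\lceil C(A+\fc)\rceil$. So \eqref{e.holder} holds on this larger range with the constant $H_k$ of (L3), taken with $M+1$ in place of $M$. Although $k$ is random, $H_k$ has all moments: sum over the values of $k$ and apply Cauchy--Schwarz. Finally, \eqref{e.growth} follows from the H\"older bound when $|z-y|\le1$, and from the linear upper bound otherwise.
\end{proof}

The next lemma is a standard decoupling; see \cite{D1} for a similar one. Fix $r\in\R$ and $\tau>0$. For a union $V$ of disjoint closed intervals, let $\cL|_V$ be the restriction of $\cL$ to the points $(z,r;y,t)$ such that $r<t\le r+2\tau$ and $z,y$ lie in the same interval of $V$.

\begin{lemma}\label{l.decouple}
Let $x\in\R$ and $w>0$. Put $V'=[x-w,x+w]$ and $V''=\R\setminus(x-9w,x+9w)$. There is a coupling of $\cL$ with two landscapes $\cL'$ and $\cL''$, independent of each other, such that
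\[
\PP\big(\cL|_{V'}=\cL'|_{V'}\text{ and }\cL|_{V''}=\cL''|_{V''}\big)\ge1-Ce^{-cw^3/\tau^2}.
\]
\end{lemma}

\begin{proof}
We work in Brownian LPP. Let $B'$ share the increments of $B$ at scaled positions in $(x-5w,x+5w)$, and let $B''$ share the other increments. Complete each field with fresh independent increments. Then $B'$ and $B''$ are independent.

In each of the three fields, and for $j\in\{\pm3,\pm7\}$, call the geodesic from $(x+jw,r-\tau)$ to $(x+jw,r+3\tau)$ a barrier. By (L4), the chance that some barrier strays by $w/2$ from its starting position is at most $Ce^{-cw^3/\tau^2}$ in the limit $n\to\infty$.

Suppose that none does. If a geodesic crosses a barrier and then crosses back, the portion in between can be replaced by the barrier without loss of energy. So geodesics with endpoints in $V'$ can be kept within $[x-4w,x+4w]$. Those with endpoints in one interval of $V''$ can be kept outside $(x-6w,x+6w)$. The two equalities therefore hold for the prelimiting weights. They define a closed event, so any subsequential limit of the three weight fields is the required coupling.
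\end{proof}

\section{Fredholm determinants and the two-point estimate}\label{s.twopoint}

In this section $f\in\cI_A$, $t\in[1,2]$, and constants are absolute.

\subsection{The transition probabilities}
Let $p(s)=(4\pi)^{-1/2}e^{-s^2/4}$ and $p_\e(s)=\e^{-1/2}p(\e^{-1/2}s)$. For complex $x$ and $z$, set
\begin{equation}\label{e.S}
S_{t,x}(z)=\frac1{2\pi i}\int_{\kappa+i\R}e^{t\zeta^3/3+x\zeta^2+z\zeta}\,d\zeta ,
\end{equation}
where $\kappa$ is any real number with $t\kappa+\re x>0$. Under $\E_{(v)}$, let $W$ be a Brownian motion of rate two started at $v$, and let $\theta_\pm=\inf\{\theta\ge0:W(\theta)\le f(\pm\theta)\}$. Define
\[
S^0_{t,x}(v,u)=S_{t,x}(v-u),\qquad S^\pm_{t,x}(v,u)=\E_{(v)}\big[S_{t,x-\theta_\pm}(W(\theta_\pm)-u)\,;\,\theta_\pm<\infty\big],
\]
and
\begin{multline*}
K(x,u;x',u')=\int_\R\Big(S^-_{t,-x}(v,u)S^0_{t,x'}(v,u')+S^0_{t,-x}(v,u)S^+_{t,x'}(v,u')\\
-S^-_{t,-x}(v,u)S^+_{t,x'}(v,u')\Big)\,dv .
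\end{multline*}
The following formula is from \cite[Section 3]{MQR}. That it describes the process defined through $\cL$ is proved in \cite{NQR}. For $x_1<\dots<x_m$,
\begin{equation}\label{e.mqr}
\PP\big(h_t(x_i)\le a_i,\ 1\le i\le m\big)=\det(I-K^{\rm ext})_{\bigoplus_iL^2(a_i,\infty)},
\end{equation}
where $K^{\rm ext}_{ij}(u,u')=K(x_i,u;x_j,u')-\mathbf 1_{i<j}\,p_{x_j-x_i}(u-u')$. The determinant is given by its Fredholm series. Note that replacing $f$ by $f(-\,\cdot)$ replaces $K(x,u;x',u')$ by $K(-x',u';-x,u)$.

For $u\in\mathbb C$, put $\psi(u)=\exp\{-2(\re u)_++\frac12(\re u)_-^2+\frac12(\im u)^2\}$.

\begin{lemma}\label{l.kernel}
The kernel $K$ is holomorphic for $|x|,|x'|<1$ and $u,u'\in\mathbb C$, and there
\begin{equation}\label{e.Kbound}
|K(x,u;x',u')|\le e^{CA^3}\psi(u)\psi(u').
\end{equation}
It is smooth in $t$, with
\begin{equation}\label{e.pde}
\partial_xK=-\partial_u^2K,\qquad\partial_tK=-\tfrac13(\partial_u^3+\partial_{u'}^3)K .
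\end{equation}
For real $x'\in[-\frac12,\frac12]$ and $0<\e\le\frac14$,
\begin{equation}\label{e.semigroup}
\int_\R K(x,u;x',c)\,p_\e(c-u')\,dc=K(x,u;x'+\e,u').
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta\ge0$, $\xi\in\R$ and $|x|<1$. Take $\kappa=2+\theta/t$ in \eqref{e.S}, so that $t\kappa+\re x-\theta\ge1$. Along the contour the modulus of the integrand is Gaussian, and integrating it gives
\[
|S_{t,x-\theta}(\xi-u)|\le\exp\big\{t\kappa^3/3-\theta\kappa^2+3\kappa^2+\kappa(\xi-\re u)+\tfrac12(\im u)^2\big\}.
\]
Here $t\kappa^3/3-\theta\kappa^2\le\frac43\kappa^2-\theta^3/6$. Also $-\kappa\re u\le-2(\re u)_++\frac12\kappa^2+\frac12(\re u)_-^2$. Taking $\theta=0$, we find that
\[
|S^0_{t,x}(v,u)|\le Ce^{2v}\psi(u).
\]
If $\xi\le A(1+\theta)$, then $\kappa\xi\le2\xi+A\theta(1+\theta)$, and hence
\[
|S_{t,x-\theta}(\xi-u)|\le e^{CA^3}\psi(u)\,e^{2\xi-\theta^3/10}\le e^{C'A^3}\psi(u)\min\{e^{2\xi-4\theta},e^{-3\xi-9\theta}\}.
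\]
This applies to $(\theta,\xi)=(\theta_\pm,W(\theta_\pm))$. Both $e^{2W(\theta)-4\theta}$ and $e^{-3W(\theta)-9\theta}$ are positive martingales, so optional stopping gives
\[
|S^\pm_{t,x}(v,u)|\le e^{CA^3}\psi(u)\min\{e^{2v},e^{-3v}\}.
\]
Integrating over $v$ proves \eqref{e.Kbound} and holomorphy.

By \eqref{e.S}, we have $\partial_xS=\partial_z^2S$, $\partial_tS=\frac13\partial_z^3S$ and $S_{t,x}*p_\e=S_{t,x+\e}$. These identities pass to $K$. The bounds above, with Cauchy's estimates in $u$ and $u'$, justify the interchanges of limits.
\end{proof}

\subsection{Two tools from complex analysis}
Both tools are classical in nature. Let $Y$ be a disjoint union of one or two copies of $[0,\infty)$.

\begin{lemma}\label{l.det}
Let $\cK$ be a continuous kernel on $Y\times Y$. Suppose that $y\mapsto\cK(y,y')$ extends holomorphically to the points within distance one of each half-line, and that $|\cK(y,y')|\le e^{P-\re y-y'}$ there, with $P\ge1$. Then $\cK$ is trace class, and $|\det(I-\cK)|\le e^{CP^3}$.
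\end{lemma}

\begin{proof}
Let $N\ge1$. Replace $y\mapsto\cK(y,y')$ by zero for $y\ge N$. On each unit interval of $[0,N)$, replace it by its Taylor polynomial of degree $N-1$ at the midpoint. The new kernel has rank at most $2N^2$. By Cauchy's estimates, it differs from $\cK$ by at most $Ce^P2^{-N}$ in Hilbert--Schmidt norm. So the singular values of $\cK$ satisfy $s_n\le Ce^{P-c\sqrt n}$, and
\[
|\det(I-\cK)|\le\prod_n(1+s_n)\le e^{CP^3}.\qedhere
\]
\end{proof}

We will use that, for continuous trace class kernels, the operator determinant equals the Fredholm series. Under the bounds of Lemma~\ref{l.det}, Hadamard's inequality makes the series converge uniformly. It is therefore holomorphic in any parameter in which the kernel is holomorphic.

\begin{lemma}\label{l.twoconst}
Let $G(\delta)=\sum_jg_j\delta^j$ be holomorphic for $|\delta|<1/4$. Suppose that $|G|\le me^\Lambda$ on this disc, where $\Lambda\ge1$, and that $|G|\le m$ on the real interval $(0,1/4)$. Then, for $j\le4$ and $\delta\in(0,1/4)$,
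\[
|g_j|\le Cm\Lambda^{2j}\qquad\text{and}\qquad\Big|G(\delta)-\sum_{j\le4}g_j\delta^j\Big|\le Cm\Lambda^{10}\delta^5 .
\]
\end{lemma}

\begin{proof}
The function $\zeta\mapsto G(\zeta^2/4)$ on the upper half of the unit disc is bounded by $m$ on the diameter. The harmonic measure of the arc, seen from $\zeta$, is $\omega(\zeta)=\frac2\pi\arg\frac{1+\zeta}{1-\zeta}\le C|\zeta|$. By the two-constants theorem, $|G(\zeta^2/4)|\le me^{\Lambda\omega(\zeta)}$. Hence $|G|\le Cm$ on the disc $|\delta|\le\Lambda^{-2}/8$.

Cauchy's estimates give the first claim, and the second for $\delta\le\Lambda^{-2}/16$. For larger real $\delta$, each of $G(\delta)$ and $g_j\delta^j$ is separately at most $Cm(\Lambda^2\delta)^5$ in absolute value.
\end{proof}

\subsection{Expansion of the two-point law}
Let $\delta\in(0,1/4)$, $x_1=-\delta^2/2$ and $x_2=\delta^2/2$. Write $h_\wedge$ and $h_\vee$ for the smaller and the larger of $h_t(x_1)$ and $h_t(x_2)$. Define
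\[
G_j(a,\delta)=\int_a^\infty(b-a)^j\,\PP(h_\wedge\le a,\ h_\vee>b)\,db,\qquad 0\le j\le3 .
\]
Let $F=F(t,a)=\PP(h_t(0)\le a)$, with primes denoting derivatives in $a$. Put $\mu=4/\sqrt\pi$.

\begin{proposition}\label{p.expand}
Each of $|F'|$, $|F''|$, $|F'''|$ and $|\partial_tF|$ is at most $CA^C(1+|a|)^{-2}$. Moreover,
\begin{align*}
G_0&=\delta^2F'+\tfrac\mu6\delta^3F''-\delta^4\big(2\partial_tF+\tfrac16F'''\big)+E_0,\\
G_1&=\tfrac\mu3\delta^3F'+\tfrac12\delta^4F''+E_1,\qquad G_2=\delta^4F'+E_2,\qquad G_3=E_3,
\end{align*}
where $|E_j|\le CA^C\delta^5(1+|a|)^{-2}$.
\end{proposition}

\begin{proof}
For $z\ge0$, let
\[
\Psi^+(z)=\PP\big(h_t(x_1)\le a,\ h_t(x_2)>a+\delta z\big).
\]
Let $\Psi^-(z)$ be the same quantity with $x_1$ and $x_2$ exchanged. It equals $\Psi^+(z)$ for the initial condition $f(-\,\cdot)$. Then
\[
G_j=G_j^++G_j^-,\qquad G_j^\pm=\delta^{j+1}\int_0^\infty z^j\Psi^\pm(z)\,dz .
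\]

\medskip\noindent\emph{Step 1: a determinant on a fixed space.}
Apply \eqref{e.mqr} with $(a_1,a_2)=(a,a+\delta z)$. Write $K^{\rm ext}=\mathbf K-N$, where $N$ is the heat kernel in block $(1,2)$.

Conjugate the first component by $e^{-u/2}$. Then $\mathbf K$ is trace class by Lemmas~\ref{l.kernel} and~\ref{l.det}. So is $N$, being the product of the Hilbert--Schmidt kernels $e^{-u/2}p_{\delta^2/2}(u-c)e^{c/4}$ and $e^{-c/4}p_{\delta^2/2}(c-u')$, with $c\in\R$. Since $N^2=0$, we have $\det(I-N)=1$, and thus
\[
\det(I+N-\mathbf K)=\det\big(I-\mathbf K(I-N)\big).
\]
This is the usual passage to a path-integral kernel \cite{BCR,MQR}. By \eqref{e.semigroup}, block $(i,2)$ of $\mathbf K(I-N)$ equals
\[
\int_{-\infty}^aK(x_i,u;x_1,c)\,p_{\delta^2}(c-u')\,dc .
\]
Substitute $c=a-\delta q$, and parametrize the two half-lines by
\[
u_1(y)=a+y,\qquad u_2(y)=a+\delta(z+y),\qquad y\ge0 .
\]
We obtain $\Psi^+(z)=\det(I-\cK^0)-\det(I-\cK^1)$, where, for $i\in\{1,2\}$,
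\begin{align*}
\cK^\lambda_{i1}(y,y')&=K\big(x_i,u_i(y);x_1,a+y'\big),\\
\cK^\lambda_{i2}(y,y')&=\lambda\delta\int_0^\infty K\big(x_i,u_i(y);x_1,a-\delta q\big)\,p(z+y'+q)\,dq .
\end{align*}
Here we used that $\cK^0$ is block triangular, so that its determinant is $\PP(h_t(x_1)\le a)$.

\medskip\noindent\emph{Step 2: complex values of $\delta$.}
These formulas make sense for complex $\lambda$ and complex $|\delta|<1/4$. Conjugate the second component by $e^{-(z+y)^2/8}$. Let $y$ lie within distance one of $[0,\infty)$. From the definition of $\psi$, and in particular from $\psi(u)\le e^{|u|^2/2}$,
\begin{gather*}
\psi(a+y)\le Ce^{a^2-\re y},\qquad\big|e^{-(z+y)^2/8}\big|\,\psi\big(a+\delta(z+y)\big)\le Ce^{a^2-\re y},\\
e^{(z+y')^2/8}\int_0^\infty\psi(a-\delta q)\,p(z+y'+q)\,dq\le Ce^{a^2-z-y'} .
\end{gather*}
By \eqref{e.Kbound}, Lemma~\ref{l.det} applies with $P=C(A^3+a^2)$ whenever $|\lambda|\le e^z$. The Schwarz lemma in the variable $\lambda$ then gives
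\[
|\Psi^+(z)|\le2e^{-z}e^{CP^3}.
\]
The same holds for $\Psi^-$. So $G_j(a,\cdot)$ extends holomorphically to $|\delta|<1/4$, where it is bounded by $\exp\{C(A+|a|)^9\}$.

\medskip\noindent\emph{Step 3: the remainder.}
For real $\delta$, Lemma~\ref{l.reg}(1) and Markov's inequality give
\[
0\le G_j\le\E\big[(h_\vee-h_\wedge)^{j+1};\ \max\{|h_\wedge|,|h_\vee|\}\ge|a|\big]\le m:=CA^C(1+|a|)^{-100}.
\]
Apply Lemma~\ref{l.twoconst} with this $m$ and with $\Lambda=C(A+|a|)^9$. The Taylor coefficients of $G_j$ up to order four are at most $CA^C(1+|a|)^{-2}$, and the remainder obeys the bound claimed for $E_j$.

By the one-point case of \eqref{e.mqr} and Lemma~\ref{l.det}, $F$ is entire in $a$. The function $\delta\mapsto F(t,a+\delta)-\mathbf 1_{a>0}$ satisfies the hypotheses of Lemma~\ref{l.twoconst} with $m$ and $\Lambda$ of the same form. This bounds $F'$, $F''$ and $F'''$. The bound on $\partial_tF$ will follow once the $\delta^4$ coefficient of $G_0$ is identified.

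\medskip\noindent\emph{Step 4: the Taylor coefficients.}
Now $f$, $t$ and $a$ are fixed, and error terms may depend on them. Since $F$ is an entire distribution function, it is positive on $\R$.

Let $K_x$ be the operator with kernel $K(x,\cdot\,;x,\cdot)$ on $L^2(a,\infty)$, and let $F_x=\det(I-K_x)$. For $x$ near zero, define the resolvent kernel
\[
R_x(x',u;u')=K(x',u;x,u')+\int_a^\infty K(x',u;x,c)\,\big[(I-K_x)^{-1}K(x,\cdot\,;x,u')\big](c)\,dc .
\]
It is holomorphic and bounded by a multiple of $\psi(u)\psi(u')$. By \eqref{e.pde}, $\partial_{x'}R_x=-\partial_u^2R_x$. Put
\[
r_{ij}(x)=F_x\,\partial_u^i\partial_{u'}^jR_x(x,u;u')\big|_{u=u'=a}.
\]

Take the Schur complement of the first block of $I-\cK^1$, and expand it as a Fredholm series. This gives
\[
\Psi^+(z)=F_{x_1}\sum_{n\ge1}\frac{(-1)^{n+1}\delta^n}{n!}\int\det\Big[R_{x_1}\big(x_2,a+\delta(z+y_i);a-\delta q_k\big)\Big]_{i,k\le n}\prod_{k\le n}p(z+y_k+q_k)\,dy_k\,dq_k .
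\]
By the bounds of Step 2, the series converges uniformly for $\delta$ near zero, also after integration against $z^j\,dz$. So Taylor coefficients may be computed term by term.

For $n\ge2$, subtract the first row of the matrix from the second, and the first column from the second. This shows that the determinant is $O(\delta^2)$. These terms thus contribute $O(\delta^4)$ to $\Psi^+$. In the term $n=1$, put $w=z+y_1$ and integrate over $z\in[0,w]$. We find that
\[
G_j^+=\frac{\delta^{j+2}}{j+1}\,F_{x_1}\int_0^\infty\!\!\int_0^\infty w^{j+1}\,p(w+q)\,R_{x_1}(x_2,a+\delta w;a-\delta q)\,dw\,dq+O(\delta^5).
\]
Since $x_2-x_1=\delta^2$, the product $F_{x_1}R_{x_1}(x_2,a+\delta w;a-\delta q)$ has the expansion
\[
r_{00}+\delta(wr_{10}-qr_{01})+\delta^2\big(\tfrac12w^2r_{20}-wq\,r_{11}+\tfrac12q^2r_{02}-r_{20}\big)+O(\delta^3),
\]
with each $r_{ij}$ evaluated at $x_1$. We also have
\[
\int_0^\infty\!\!\int_0^\infty w^iq^k\,p(w+q)\,dw\,dq=\frac{i!\,k!}{(i+k+1)!}\int_0^\infty s^{i+k+1}p(s)\,ds .
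\]
The last integral equals $1$, $\mu$ and $6$ when $i+k$ equals $1$, $2$ and $3$. Therefore, up to errors $O(\delta^5)$,
\begin{align*}
G_0^+&=\tfrac12\delta^2r_{00}+\mu\delta^3\big(\tfrac13r_{10}-\tfrac16r_{01}\big)+\tfrac14\delta^4(r_{20}-2r_{11}+r_{02}),\\
G_1^+&=\tfrac\mu6\delta^3r_{00}+\tfrac14\delta^4(3r_{10}-r_{01}),\qquad G_2^+=\tfrac12\delta^4r_{00},\qquad G_3^+=0 .
\end{align*}
Reflecting $f$ transposes the kernel. So $G_j^-$ is given by the same formulas with $r_{ij}(x_1)$ replaced by $r_{ji}(x_2)$. Now $r_{00}(x_1)+r_{00}(x_2)=2r_{00}(0)+O(\delta^4)$, and in all other terms the base point may be moved to zero at a cost of $O(\delta^5)$. With $r_{ij}=r_{ij}(0)$ from now on, we get, up to errors $O(\delta^5)$,
\begin{equation}\label{e.coeff}
\begin{aligned}
G_0&=\delta^2r_{00}+\tfrac\mu6\delta^3(r_{10}+r_{01})+\tfrac12\delta^4(r_{20}-2r_{11}+r_{02}),\\
G_1&=\tfrac\mu3\delta^3r_{00}+\tfrac12\delta^4(r_{10}+r_{01}),\qquad G_2=\delta^4r_{00},\qquad G_3=0 .
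\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 5: the coefficients as derivatives of $F$.}
This step uses the resolvent calculus of \cite{TW,QR}. Write $R(u,u')=R_0(0,u;u')$, which depends on $a$. Differentiating the endpoint of $L^2(a,\infty)$ gives
\[
\partial_a\log F=R(a,a),\qquad\partial_aR(u,u')=-R(u,a)R(a,u').
\]
It follows that $r_{ij}'=r_{i+1,j}+r_{i,j+1}$ when $i=0$ or $j=0$, since the quadratic terms then cancel. Thus
\begin{equation}\label{e.ader}
F'=r_{00},\qquad F''=r_{10}+r_{01},\qquad F'''=r_{20}+2r_{11}+r_{02}.
\end{equation}
On $L^2(a,\infty)$ we have $R=K_0(I-K_0)^{-1}=(I-K_0)^{-1}K_0$. By \eqref{e.pde} and cyclicity of the trace,
\[
\partial_t\log F=-\operatorname{Tr}\big[(I-K_0)^{-1}\partial_tK_0\big]=\frac13\int_a^\infty\big[(\partial_u^3+\partial_{u'}^3)R\big](c,c)\,dc .
\]
Since $\partial_u^3+\partial_{u'}^3=(\partial_u+\partial_{u'})(\partial_u^2-\partial_u\partial_{u'}+\partial_{u'}^2)$, the integrand is a total derivative. Hence
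\begin{equation}\label{e.tder}
\partial_tF=-\tfrac13(r_{20}-r_{11}+r_{02}).
\end{equation}
Together, \eqref{e.ader} and \eqref{e.tder} give
\[
r_{20}-2r_{11}+r_{02}=-4\partial_tF-\tfrac13F'''.
\]
Substituting into \eqref{e.coeff} completes the proof.
\end{proof}

\subsection{Deriving Theorem~\ref{t.twopoint}}
For $t,t'\in[1,2]$,
\[
\E\beta(h_{t'}(0))-\E\beta(h_t(0))=-\int\beta'(a)\big(F(t',a)-F(t,a)\big)\,da .
\]
The function $\partial_tF$ is continuous, and it is dominated by Proposition~\ref{p.expand}. So $\partial_t\E\beta(h_t(0))=-\int\beta'\,\partial_tF\,da$. This is continuous in $t$ and at most $CA^C$ in absolute value. For $\e\ge1/16$, every term in the theorem is now at most $CA^C$, by Lemma~\ref{l.reg}(1).

Let $\e=\delta^2<1/16$. Note that
\[
\big(\beta(h_\vee)-\beta(h_\wedge)\big)(h_\vee-h_\wedge)=\iint_{h_\wedge\le a<b<h_\vee}\big(\beta'(a)+\beta'(b)\big)\,da\,db .
\]
Take expectations, and expand $\beta'(b)$ about $a$. The result is
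\[
\e^2\,\E\big[\nabla_\e\beta(h_t)(0)\,\nabla_\e h_t(0)\big]=\int\big(2\beta'G_0+\beta''G_1+\tfrac12\beta'''G_2\big)\,da+O\Big(\int G_3\,da\Big).
\]
We insert Proposition~\ref{p.expand} and integrate by parts.
\begin{itemize}
\item The coefficient of $\delta^2$ is $2\E\beta'(h_t(0))$.
\item The coefficient of $\delta^3$ is $\frac\mu3\int(\beta'F''+\beta''F')\,da=0$.
\item The coefficient of $\delta^4$ is
\[
\int\big(-4\beta'\partial_tF-\tfrac13\beta'F'''+\tfrac12\beta''F''+\tfrac12\beta'''F'\big)\,da=4\,\partial_t\E\beta(h_t(0))-\tfrac13\E\beta'''(h_t(0)).
\]
\end{itemize}
The remainder is at most $CA^C\delta^5$. Dividing by $\delta^4$ proves the theorem. \qed

\section{Collective control on the defect}\label{s.collective}

Fix $f\in\cI_A$, $\beta\in\cB$ and $M\ge2$. Define
\[
N_\e(r,z)=\frac14\Big(\nabla_\e\beta(h_r)(z)\,\nabla_\e h_r(z)-\frac2\e\beta'(h_r(z))\Big)+\frac1{12}\beta'''(h_r(z)).
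\]
The \emph{defect} of a time interval $J=[s,t]$ at the position $z$ is
\[
D(J;z)=\beta(h_t(z))-\beta(h_s(z))-\int_s^tN_\e(r,z)\,dr .
\]
It is additive in $J$. Theorem~\ref{t.twopoint} implies that
\begin{equation}\label{e.meandefect}
|\E D(J;0)|\le CA^C\e^{1/2}\qquad\text{for }J\subseteq[1,2]\text{ and }\e\le1,
\end{equation}
with $C$ absolute.

From now on, $\eta\in(0,1/4)$, and $C$ may depend on $A$, $M$, $p$ and $\eta$. The symbol $C_0$ denotes an absolute constant; it is important that $C_0$ does not depend on $\eta$. We write $\sigma=\e^{3/2}$, and take $H$ from Lemma~\ref{l.reg}(2) with $2M$ in place of $M$. We may assume that $\e$ is small in terms of these parameters, since the bounds below are otherwise immediate from that lemma.

\begin{proposition}\label{p.collective}
For every $M$-rectangle $[x,y]\times[s,t]$ and every even $p\ge2$,
\[
\Big\|\int_x^yD([s,t];z)\,dz\Big\|_p\le C\e^{1/4-C_0\eta}.
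\]
\end{proposition}

\subsection{The defect at a single position}

\begin{lemma}\label{l.point}
Let $|z|\le M$, and let $J\subseteq[M^{-1},M]$ be an interval.
\begin{enumerate}
\item If $J$ has length at most $\sigma$, then $|D(J;z)|\le CH^2\e^{1/2-2\eta}$.
\item If $\sigma\le\tau\le1$, $r\ge(2M)^{-1}$ and $J\subseteq[r+\tau,r+2\tau]$, then $\|\E_rD(J;z)\|_p\le C\e^{1/2-C_0\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e.holder}, $|N_\e|\le CH^2\e^{-1-2\eta}$, and the increment of $\beta(h)$ over $J$ is at most $H\sigma^{1/3-\eta}$. This proves (1).

For (2), apply the scaling principle \eqref{e.scaling} with $\ell=\tau^{2/3}\in[\e,1]$. Set
\[
\hat\beta(a)=\ell^{-1/2}\beta\big(h_r(z)+\ell^{1/2}a\big),
\]
which lies in $\cB$ because $\ell\le1$. Let $\hat D$ be the defect formed from $\hat h$ and $\hat\beta$, with $\e/\ell$ in place of $\e$. A change of variables gives $D(J;z)=\ell^{1/2}\hat D(\hat J;0)$, where $\hat J=\tau^{-1}(J-r)\subseteq[1,2]$.

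We have $\hat h_0(0)=0$, and \eqref{e.growth} gives $\hat h_0(y)\le2H\e^{-\eta}(1+|y|)$. So $\hat h_0\in\cI_{2H\e^{-\eta}}$. By \eqref{e.meandefect},
\[
|\E_rD(J;z)|\le\ell^{1/2}\cdot C(H\e^{-\eta})^{C_0}(\e/\ell)^{1/2}=C(H\e^{-\eta})^{C_0}\e^{1/2}.
\]
Since $H$ has all moments, (2) follows.
\end{proof}

\subsection{Cancellation in space}

\begin{lemma}\label{l.space}
Let $\sigma\le\tau\le(8M)^{-1}$, and let $J\subseteq[M^{-1},M]$ be an interval. Suppose that $r_0<r_1$ satisfy one of the following:
\begin{enumerate}
\item[(a)] $\tau=\sigma$, $r_1=r_0+2\tau$ and $J\subseteq[r_0+\tau,r_0+2\tau]$;
\item[(b)] $r_1-r_0\in\{\tau,2\tau\}$ and $J\subseteq[r_1+\tau,r_1+2\tau]$.
\end{enumerate}
Put $Y(z)=\E_{r_1}D(J;z)-\E_{r_0}D(J;z)$. Then, for $[x,y]\subseteq[-M,M]$ and even $p$,
\[
\Big\|\int_x^yY(z)\,dz\Big\|_p\le C\tau^{1/3}\e^{1/2-C_0\eta}.
\]
\end{lemma}

\begin{proof}
Note that $r_0\ge(2M)^{-1}$. Lemma~\ref{l.point} and the conditional Jensen inequality give
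\begin{equation}\label{e.Y}
\|Y(z)\|_p\le C\e^{1/2-C_0\eta}.
\end{equation}
Put $\ell=\tau^{2/3}$ and $w=\ell\e^{-2\eta}$. If $w\ge1$, then $\tau^{1/3}\ge\e^\eta$, and \eqref{e.Y} suffices. So assume that $w<1$.

\medskip\noindent\emph{Localization.}
Let $\Omega_\e=\{H\le\e^{-\eta},\ \fc\le\e^{-\eta}\}$. Its complement has probability $O(\e^\infty)$. Take times $r'<r$ in $[(2M)^{-1},M]$ with $r-r'\in[\tau,2\tau]$, and a point $|v|\le M+1$. Let $v'$ maximize $h_{r'}(v')+\cL(v',r';v,r)$, and write $|v'-v|=\ell\vartheta$.

Compare $v'$ with the competitor $v$, using \eqref{e.growth} and (L2), and divide by $\ell^{1/2}$. On $\Omega_\e$, this gives
\[
\tfrac12\vartheta^2\le\e^{-2\eta}\vartheta^{1/2-\eta}+\e^{-\eta}\vartheta+C\e^{-\eta}\log^2\big((2+\vartheta)/\e\big).
\]
For small $\e$ this forces $\vartheta\le\e^{-2\eta}/3$. That is, $|v'-v|\le w/3$.

Let $g=h_{r_0}$ and $V_z=[z-w,z+w]$. For $r\in J$ and $|v-z|\le\e$, define
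\[
h^z_r(v)=
\begin{cases}
\displaystyle\max_{v_0\in V_z}\big(g(v_0)+\cL(v_0,r_0;v,r)\big)&\text{in case (a)},\\[2mm]
\displaystyle\max_{v_0,v_1\in V_z}\big(g(v_0)+\cL(v_0,r_0;v_1,r_1)+\cL(v_1,r_1;v,r)\big)&\text{in case (b)}.
\end{cases}
\]
Since $\e\le w/3$, the displacement bound shows that $h^z=h$ on $\Omega_\e$. On every outcome, $|h^z|\le H+C\fc$: indeed $h^z\le h$, and a lower bound comes from choosing $v_0=v_1=v$.

Define $D^z$ and $Y^z$ as $D(J;z)$ and $Y(z)$ are defined, with $h^z$ in place of $h$. Both $D^z$ and $D(J;z)$ are bounded by $C\e^{-2}(H+\fc)^2$, and they agree on $\Omega_\e$. So $\|Y^z-Y(z)\|_q=O(\e^\infty)$ for every $q$.

By independence of the landscape on disjoint time intervals, $Y^z$ is a function of $g$ and of $\cL|_{V_z}$, where the restriction is the one in Lemma~\ref{l.decouple} with $r=r_0$. Moreover, $\E[Y^z\mid g]=0$.

\medskip\noindent\emph{Moments.}
We have
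\[
\E\Big(\int_x^yY(z)\,dz\Big)^p=\int_{[x,y]^p}\E\prod_{i=1}^pY(z_i)\,dz_1\cdots dz_p .
\]
Suppose that some point, say $z_1$, is at distance at least $10w$ from all the others. Apply Lemma~\ref{l.decouple} with centre $z_1$, taking the coupling to be independent of $g$. Evaluate $Y^{z_1}$ on $\cL'$, and the other $Y^{z_i}$ on $\cL''$. The product then has mean zero, by conditional independence given $g$. The coupling fails with probability at most $C\exp\{-c\e^{-6\eta}\}$. So H\"older's inequality shows that $\E\prod_iY(z_i)=O(\e^\infty)$.

For the remaining tuples, join two indices when their points are closer than $10w$. The resulting graph has at most $p/2$ components, so these tuples have volume at most $Cw^{p/2}$. On them we use \eqref{e.Y} and H\"older's inequality. Since $w^{1/2}=\tau^{1/3}\e^{-\eta}$, the lemma follows.
\end{proof}

\subsection{Cancellation in time: the proof of Proposition~\ref{p.collective}}
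Let $\tau_k=2^k\sigma$, and let $k_*$ be maximal subject to $\tau_{k_*}\le(8M)^{-1}$. Let $\mathcal J_k$ be the set of intervals $J=[j\tau_k,(j+1)\tau_k]$, $j\in\mathbb Z$, whose interiors meet $[s,t]$. For such an interval, put
\[
r(J)=(j-1)\tau_k,\qquad X_J=\int_x^yD(J\cap[s,t];z)\,dz .
\]
Let $J^+\in\mathcal J_{k+1}$ be the interval that contains $J$. Then $r(J)-r(J^+)\in\{\tau_k,2\tau_k\}$. By additivity of the defect,
\begin{multline}\label{e.telescope}
\int_x^yD([s,t];z)\,dz=\sum_{J\in\mathcal J_0}\big(X_J-\E_{r(J)}X_J\big)\\
+\sum_{k=0}^{k_*-1}\sum_{J\in\mathcal J_k}\big(\E_{r(J)}X_J-\E_{r(J^+)}X_J\big)+\sum_{J\in\mathcal J_{k_*}}\E_{r(J)}X_J .
\end{multline}
The last sum has at most $C$ terms. By Lemma~\ref{l.point}(2), its $L^p$ norm is at most $C\e^{1/2-C_0\eta}$.

Every other summand has the form $\E_{r_1}X_J-\E_{r_0}X_J$. It is covered by Lemma~\ref{l.space}: by case (a) in the first sum, and by case (b) in the second.

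Consider the first sum, or the inner sum for one value of $k$. Within it, $r_1-r_0\le2\tau_k$, and $r_1$ advances by $\tau_k$ from one interval to the next. So the terms with $j$ even form a martingale difference sequence, as do the terms with $j$ odd. There are at most $C/\tau_k$ terms. By Burkholder's inequality, the sum has $L^p$ norm at most
\[
C\tau_k^{-1/2}\cdot\tau_k^{1/3}\e^{1/2-C_0\eta}=C\,2^{-k/6}\,\e^{1/4-C_0\eta}.
\]
Summing over $k$ in \eqref{e.telescope} proves the proposition. \qed

\section{The evolution equation: proving Theorems~\ref{t.main} and~\ref{t.chain}}\label{s.proofs}

\subsection{Deriving the two theorems}
Theorem~\ref{t.main} is the case $\beta(a)=a$ of Theorem~\ref{t.chain}, so we prove the latter. Suppose first that $\beta\in\cB$. Let $Z_\e$ be the supremum over $M$-rectangles of $\big|\int_x^yD([s,t];z)\,dz\big|$.

Take a grid in $[-M,M]\times[M^{-1},M]$ of mesh at most $\e^2$ in space and at most $\sigma$ in time. It determines at most $C\e^{-7}$ rectangles. By Lemma~\ref{l.point}(1), the defect of any time interval in $[M^{-1},M]$ is at most $CH^2\e^{-1-2\eta}$. By this bound and the same lemma, rounding a rectangle to the grid changes the integral by at most $CH^2\e^{1/2-2\eta}$. Proposition~\ref{p.collective} thus gives
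\[
\|Z_\e\|_p\le C\e^{1/4-C_0\eta-7/p}
\]
for even $p$. Since $\eta$ may be taken small and $p$ large, this proves the stated error bound for every $p\ge1$.

For almost sure convergence, put $\e_n=n^{-1/12}$. The error bound gives $\E Z_{\e_n}^{120}\le C\e_n^{15}$, which is summable. So $Z_{\e_n}\to0$ almost surely. If $\e\in[\e_{n+1},\e_n]$, then $|\e-\e_n|\le\e_n^{13}$. By \eqref{e.holder},
\[
|N_\e-N_{\e_n}|\le CH^2\big(\e_n^{-2+13/4}+\e_n^{-3+13}\big)
\]
on $[-M,M]\times[M^{-1},M]$. Hence $Z_\e\to0$ almost surely.

Finally, let $\beta\in C^4(\R)$. For each integer $k$, choose a multiple of an element of $\cB$ that agrees with $\beta$ on $[-k,k]$. The formula is linear in $\beta$, so it holds almost surely for all these functions. As $h$ is locally bounded, it holds for $\beta$. \qed

\subsection{Deriving Corollary~\ref{c.burgers}}
Work on the event that \eqref{e.main} holds for every integer $M\ge2$. Write $Q_w=(\nabla_wh)^2-2/w$. Since $\int\rho'=0$,
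\[
(\fu*\rho_\e)^2(z)=-\frac1{2\e^2}\iint\big(h(z-\e a)-h(z-\e b)\big)^2\rho'(a)\rho'(b)\,da\,db .
\]
Integration by parts gives
\[
-\iint|a-b|\,\rho'(a)\rho'(b)\,da\,db=2\|\rho\|_2^2,\qquad-\frac12\iint(a-b)^2\rho'(a)\rho'(b)\,da\,db=1 .
\]
The first of these identities shows that
\[
(\fu*\rho_\e)^2(z)-\frac{2\|\rho\|_2^2}\e=-\frac12\iint(a-b)^2\,Q_{\e|a-b|}\Big(z-\e\,\frac{a+b}2\Big)\rho'(a)\rho'(b)\,da\,db .
\]
Integrate over a rectangle $[x,y]\times[s,t]$. By Theorem~\ref{t.main} and the continuity of $h$, the integral of the shifted $Q$ tends to $4\int_x^y(h_t-h_s)\,dz$. The convergence is uniform over $M$-rectangles and over $a\ne b$ in the support of $\rho$. By the second identity, the integral of the left-hand side has the same limit.

A smooth test function is an integral of indicators of rectangles against its mixed derivative. So we have convergence as distributions, which is the first equation. The second follows by differentiating in $x$. The claim about $t\searrow0$ follows from (L2), the continuity of $f$ and its linear upper bound. \qed

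\subsection{Deriving Corollary~\ref{c.airy}}
For narrow wedge and for flat initial data, scaling gives $\E h_t(0)=t^{1/3}\E h_1(0)$. So at $t=1$ and $x=0$, the coefficient of $\e^2$ in \eqref{e.second} is $\frac43\E h_1(0)$.

In the narrow wedge case, $h_1(x)=\mathcal A_2(x)-x^2$. The parabola cancels from the symmetric increment, and $\E h_1(0)=m_2$. Stationarity of $\mathcal A_2$ gives the claim for $i=2$.

In the flat case, $h_1(x)=2^{1/3}\mathcal A_1(2^{-2/3}x)$, and $2\mathcal A_1(0)$ has the GOE law \cite{MQR}. Thus $\E h_1(0)=2^{-2/3}m_1$. Apply \eqref{e.second} with $2^{2/3}\e$ in place of $\e$, and divide by $2^{2/3}$. This gives the claim for $i=1$. \qed

\end{document}
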